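\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\en}{\mathsf e}
\newcommand{\sa}{\mathsf a}
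\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dive}{div}
\newcommand{\step}[2]{\medskip\noindent{\bf #1} {\sl #2}\par\smallskip}

\title[Eddy viscosity and simultaneous controllability]{Eddy Viscosity and Simultaneous Controllability\\ for the Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Controllability theorems for the Navier--Stokes equations compute a force from the initial datum. We prove that, on the two- and three-dimensional torus, a bound on the initial energy is all one needs to know. Given such a bound, a time, a target and a tolerance, a single smooth force steers every Leray--Hopf solution to within the tolerance of the target. The force acts only on the Fourier modes with $|k|^2\le2$. The mechanism is an eddy viscosity: we show that such forces can make the fluid behave, in the limit, as if its viscosity had any prescribed larger value. This effect was known for passive scalars and for fluid models with an added transport term. We obtain it for the unmodified equations, in which stirring also feeds energy into perturbations. As a further application, we construct time-periodic flows that attract an arbitrarily large energy ball at an arbitrarily large exponential rate.
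\end{abstract}

\maketitle

\section{Introduction}

A viscous incompressible fluid on the torus $\T^d=\R^d/(2\pi\Z)^d$, $d\in\{2,3\}$, driven by a body force $F$, obeys the Navier--Stokes equations
\begin{equation}\label{NS}
\partial_t u+u\cdot\nabla u+\nabla p=\Delta u+F,\qquad \dive u=0 .
\end{equation}
Any positive viscosity can be reduced to $1$ by rescaling time and velocity. We denote by $H$ the space of divergence-free $L^2$ fields with zero mean, and by $\|\cdot\|$ its norm. Every datum in $H$ has a Leray--Hopf solution. As in \cite{RRS}, this term includes the energy inequality from time $0$ and from almost every later time. In dimension three, Leray--Hopf solutions need not be unique \cite{ABC}.

\medskip

It is well understood how to steer \eqref{NS} when the initial datum is known. Global exact controllability goes back to Coron--Fursikov \cite{CF} and Fursikov--Imanuvilov \cite{FI}; see \cite{CMS,NoSlip,SmallTime} for domains with boundary. Agrachev and Sarychev \cite{AS} discovered that a few Fourier modes suffice for approximate controllability in dimension two, and Shirikyan \cite{Sh} proved this in dimension three. Very recently, Buffe, Duca and Parada \cite{BDP} obtained it with forces that are both finite-dimensional and localized. In all these results the force is computed from the datum. Feedback laws, such as those in \cite{Feed}, do not use the datum but measure the solution as it evolves.

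In this paper we ask whether \emph{one force, chosen in advance, can steer all solutions at once}. For finite-dimensional systems such questions belong to ensemble control \cite{AS2} and vibrational control \cite{Me}. For \eqref{NS} with large data and short times the question has, to our knowledge, remained open, even in dimension two and even for unrestricted smooth forces.

\medskip

The difficulty is that the force drops out of the equation for the difference of two solutions. If $U$ is a smooth solution, then $w=u-U$ solves
\begin{equation}\label{diff}
\partial_t w+w\cdot\nabla w+U\cdot\nabla w+w\cdot\nabla U+\nabla p=\Delta w ,
\end{equation}
and formally
\begin{equation}\label{prod}
\frac12\frac{d}{dt}\|w\|^2+\|\nabla w\|^2=-\int_{\T^d}(w\cdot\nabla U)\cdot w\,dx .
\end{equation}
Thus we have to find a stirring field $U$ that makes all solutions of \eqref{diff} decay quickly. This ties the question to Boussinesq's hypothesis, according to which small-scale motion acts on large scales as an additional, \emph{eddy}, viscosity.

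Without the term $w\cdot\nabla U$, the right-hand side of \eqref{prod} vanishes and much is known. Stirring can accelerate the decay of a passive scalar at will \cite{CKRZ}, and transport noise produces an eddy diffusivity \cite{Ga}. Flandoli and Luo \cite{FL} obtained an arbitrarily large eddy viscosity by adding a transport noise to the three-dimensional vorticity equation, and a deterministic version is given in \cite{FHLN}. These are the results closest to ours. They concern a modified equation, and the obstruction created by the missing stretching term is discussed in \cite{FL}. The derivations of transport noise from additive forces in \cite{FP,DP} also start from two-scale models rather than from \eqref{NS}. For the true equation \eqref{diff}, strong stirring typically causes instability \cite{MS}. Formal multiscale expansions give eddy viscosities of either sign \cite{DF}, and first-order terms that can dominate them \cite{FSS}.

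\medskip

Our first result answers the question in the affirmative, with a fixed finite-dimensional space of controls. Let $E\subset H$ consist of the trigonometric polynomials with frequencies $1\le|k|^2\le2$. Its dimension is $8$ if $d=2$ and $36$ if $d=3$.

\begin{maintheorem}[One force for all initial data]\label{tA}
Let $R,T,\epsilon>0$, $u_1\in H$ and $h\in L^2(0,T;H)$. There exists $f\in C_c^\infty((0,T);E)$ such that every Leray--Hopf solution of \eqref{NS} with $F=h+f$ and $\|u(0)\|\le R$ satisfies
\[
\|u(T)-u_1\|\le\epsilon .
\]
\end{maintheorem}

No regularity or compactness is required of the set of data, and the conclusion holds for all solutions issuing from each datum. In dimension two, with $h=0$, the statement is optimal in two respects. One cannot take $\epsilon=0$, by backward uniqueness \cite{BT}, and $f$ must depend on $R$ (Remark~\ref{r:R}). On an infinite time interval, however, one force serves all finite energies.

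\begin{corollary}\label{cor}
Let $v_k\in H$ and $\epsilon_k>0$ be arbitrary sequences. There exists $f\in C^\infty([0,\infty);E)$ such that every Leray--Hopf solution of \eqref{NS} with $F=f$ satisfies $\|u(k)-v_k\|\le\epsilon_k$ for all integers $k\ge\|u(0)\|+1$.
\end{corollary}

Behind Theorem~\ref{tA} lies our second result, a deterministic form of Boussinesq's hypothesis for the unmodified equations.

\begin{maintheorem}[Eddy viscosity of any size]\label{tB}
Let $\kappa,T>0$ and $h\in L^2(0,T;H)$. There exist forces $f_j\in C_c^\infty((0,T);E)$ and divergence-free fields $U_j\in C_c^\infty((0,T)\times\T^d)$, with $U_j\to0$ in the sense of distributions, that have the following property. Let $u_0\in H$, and let $u_j$ be any Leray--Hopf solution of \eqref{NS} with datum $u_0$ and force $h+f_j$. Then a subsequence of $u_j-U_j$ converges in $L^2((0,T)\times\T^d)$ to a Leray--Hopf solution of
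\[
\partial_t v+v\cdot\nabla v+\nabla p=(1+\kappa)\Delta v+h,\qquad \dive v=0,\qquad v(0)=u_0 .
\]
\end{maintheorem}

In our third result we allow more Fourier modes in the force. In exchange, the estimate is proportional to the size of the datum, so it can be iterated.

\begin{maintheorem}[Enhanced dissipation by a periodic force]\label{tC}
Let $R,T,\lambda>0$. There exists a smooth solution $U$ of \eqref{NS} with a smooth force $F$, both $T$-periodic in time and with $U(0)=0$, such that every Leray--Hopf solution with force $F$ and $\|u(0)\|\le R$ satisfies
\[
\|u(kT)\|\le e^{-\lambda kT}\|u(0)\|\quad\text{for }k\in\N,
\qquad
\|u(t)-U(t)\|\le Ce^{-\lambda t}\|u(0)\|\quad\text{for }t\ge0,
\]
where $C$ does not depend on $u$.
\end{maintheorem}

The proofs use compactness and give no bound on the size of the forces. They do not show that three-dimensional solutions stay smooth while the force acts.

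\medskip

Let us describe the argument informally. We do not try to make the right-hand side of \eqref{prod} small. Instead we use the term $w\cdot\nabla U$ to generate a new first-order operator acting on $w$, which we call the \emph{virtual drift}. It is a limit of commutators of linearized Euler operators. Unlike these operators it is skew-adjoint, so it does no work at any amplitude, and it can be homogenized into as large a viscosity as we wish. The identification of this operator (Lemma~\ref{l:comm}) is the first new ingredient. The second is an averaging theorem for commutators that applies to all Leray--Hopf solutions (Proposition~\ref{p:osc}).

The other tools are adaptations of known ones. Generating commutators by fast oscillations is classical for ordinary differential equations \cite{KJ}. The first-order stress we obtain is an instance of the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}. The homogenization step is a form of Taylor dispersion \cite{Ta}, proved with oscillating test functions \cite{MT}, and we activate one shear at a time as in \cite{AV}. The reduction to the space $E$ follows the method of \cite{AS,Sh}.

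\medskip

\noindent{\bf Plan of the paper.} Section~\ref{s:heur} explains the mechanism heuristically. Section~\ref{s:prelim} sets up a notion of convergence for equations with possibly non-unique solutions. In Section~\ref{s:drift} we construct the virtual drift and show that it converges to an eddy viscosity. We realize it by an actual velocity field in Section~\ref{s:real}, and by a low-mode force in Section~\ref{s:low}. The main results are proved in Section~\ref{s:proofs}.

\section{Strategy and heuristics}\label{s:heur}

The computations in this section are formal and are not used in the proofs.

\subsection{The Doppler effect}
Fix a direction $n$ and a unit vector $\alpha\perp n$. Neglecting viscosity, the force $A\omega\,\alpha\sin(Kn\cdot x-\omega t)$ drives the travelling shear wave $A\alpha\cos(Kn\cdot x-\omega t)$. In the presence of a uniform stream $w$ the fluid feels a shifted frequency, and the same force drives a wave of amplitude $A\omega/(\omega-Kn\cdot w)$. For large $\omega$, the mean Reynolds stress therefore changes by
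\[
\frac{A^2K}{\omega}\,(n\cdot w)\,\alpha\otimes\alpha .
\]
This stress is linear in $w$, although the force does not depend on $w$. Its sign is that of $\omega$.

\subsection{A stress that does no work}
Summing over an orthonormal basis $\alpha$ of $n^\perp$ gives a multiple of $(n\cdot w)\,n\otimes n$, up to a pressure. By modulating the waves we obtain in this way the term
\[
n\,(n\cdot\nabla)\big(c(x)\,n\cdot w\big)
\]
in the equation for $w$. If $c$ is constant in the direction $n$, this operator is skew-adjoint. It transports the component $n\cdot w$ along $n$ with speed $c$, and no stretching accompanies it.

\subsection{From transport to viscosity}
Take $c=N\cos(Nm\cdot x)$ with $m\perp n$ and $N$ large. The energy moved to frequency $N$ is dissipated by the molecular viscosity. On large scales this results in a dissipation proportional to $\|(n\cdot\nabla)(n\cdot w)\|^2$, with a coefficient quadratic in the amplitude of $c$. Alternating among finitely many directions $n$ yields a multiple of $\|\nabla w\|^2$.

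\subsection{The order of the parameters}
We choose first $\kappa$, then $N$, then $K$, then $\omega$, and finally the frequencies of the oscillations that transfer the force to $E$. Each is large in terms of the previous ones. At every stage we work with an equation that has an energy inequality, and we compare its entire set of weak solutions with that of the preceding equation.

\section{Notation and preliminaries}\label{s:prelim}

\subsection{Operators}
The torus carries the normalized Lebesgue measure. We set $V=H\cap H^1$, with norm $\|\nabla w\|\ge\|w\|$, and write $\la\cdot,\cdot\ra$ for both the $L^2$ product and the duality between $V'$ and $V$. Let $\cP\subset H$ be the space of real trigonometric polynomials, and $H_k\subset\cP$ the subspace with frequencies $\pm k$. The orthogonal projection $\PP$ onto $H$ acts on the frequency $k\ne0$ as the projection $P_k$ onto $k^\perp$, and $P_0=0$. We denote by $\Pi_\Lambda$ the projection onto the frequencies $|k|\le\Lambda$.

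Let $B(a,b)=\PP(a\cdot\nabla b)$. For $a\in\cP$ we define
\[
L_aw=B(a,w)+B(w,a),\qquad S_aw=\tfrac12\PP\big((\nabla a+\nabla a^{\mathsf T})w\big).
\]
The operator $L_a$ is bounded from $V$ to $H$. The operator $S_a$ is symmetric, and bounded on $H$ and on $V$. Integration by parts gives $L_a^*=2S_a-L_a$ on $V$. Hence the commutator $[L_a,L_b]$ belongs to $\cL(V,V')$, and for $w\in V$
\begin{equation}\label{forms}
\la L_aw,w\ra=\la S_aw,w\ra,\qquad
\la[L_a,L_b]w,w\ra=2\la L_bw,S_aw\ra-2\la L_aw,S_bw\ra .
\end{equation}
Extending $L_aw$ complex-bilinearly, we have for $\alpha\cdot p=0$ and $v\cdot k=0$
\begin{equation}\label{symbol}
L_{\alpha e^{ip\cdot x}}(ve^{ik\cdot x})=iP_{k+p}\big[(\alpha\cdot k)v+(v\cdot p)\alpha\big]e^{i(k+p)\cdot x}.
\end{equation}
In the two scalar products on the right, both $k$ and $p$ may be replaced by $k+p$.

Until Section~\ref{s:proofs} we fix $\kappa>0$ and $0<T_1\le T$, and we set
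\[
G_*(t)=-\kappa\one_{(0,T_1)}(t)\,\Delta .
\]
We denote by $\cD$ the set of smooth maps, compactly supported in $(0,T_1)$, with values in some finite-dimensional subspace of $\cP$.

\subsection{Systems and their solutions}
A \emph{system} is a pair $\sa=(G,g)$, where $G:(0,T)\to\cL(V,V')$ is bounded and measurable and $g\in L^2(0,T;H)$. It stands for the equation
\begin{equation}\label{sys}
\partial_tw+\mu B(w,w)+G(t)w=\Delta w+g .
\end{equation}
Values $\mu\ne1$ are needed only for Theorem~\ref{tC}.

\begin{definition}\label{d:sol}
A \emph{solution} of $\sa$ is a triple $(w,\mu,M)$ with $\mu,M\ge0$ such that:
\begin{itemize}
\item[(i)] $w:[0,T]\to H$ is weakly continuous, $w\in L^2(0,T;V)$, and \eqref{sys} holds when tested with any $\varphi\in\cP$;
\item[(ii)] the \emph{energy function}
\[
\en(t)=\|w(t)\|^2+2\int_0^t\big(\|\nabla w\|^2+\la Gw,w\ra-\la g,w\ra\big)
\]
satisfies $\en(t)\le M^2$ for all $t$, and $\en(t)\le\en(s)$ for almost every $s$ and all $t\ge s$.
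\end{itemize}
We write $\Sigma_R(\sa)$ for the set of solutions with $\mu,M\le R$.
\end{definition}

Leray--Hopf solutions of \eqref{NS} are the solutions of $(0,F)$ with $\mu=1$ and $M=\|u(0)\|$. By the product rule, \eqref{sys} can be tested with any smooth function of time with values in a finite-dimensional subspace of $\cP$.

The function $\en$ is lower semicontinuous, so it suffices to check (ii) for almost every $t$. Condition (ii) implies $\en'\le0$ in the sense of distributions. We may therefore apply Gr\"onwall's lemma to $\|w\|^2$, starting either at time $0$ with the value $M^2$ or at almost any later time.

\begin{lemma}\label{l:shift}
Let $G\in\{0,G_*\}$, let $(w,1,M)$ solve $(G,g)$, and let $Z$ be a smooth map from $[0,T]$ to a finite-dimensional subspace of $\cP$. Then $(w-Z,1,M+\|Z(0)\|)$ solves
\[
\big(G+L_Z,\ g-\partial_tZ-B(Z,Z)+\Delta Z-GZ\big).
\]
\end{lemma}

\begin{proof}
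The equation for $z=w-Z$ follows by substitution. Write $\|z\|^2=\|w\|^2-2\la w,Z\ra+\|Z\|^2$ and compute the derivative of $\la w,Z\ra$ from \eqref{sys}. Since $\la B(v,v),v\ra=0$ for $v\in V$, the difference between the energy functions of $z$ and $w$ has zero derivative. Its value is $\|Z(0)\|^2-2\la w(0),Z(0)\ra$, and $\|w(0)\|\le M$.
\end{proof}

For $U\in\cD$ we set
\[
f_U=\partial_tU+B(U,U)-\Delta U\in\cD,\qquad \sa[U,F]=(L_U,\,F-f_U).
\]
By Lemma~\ref{l:shift}, if $(u,1,M)$ solves $(0,F)$, then $(u-U,1,M)$ solves $\sa[U,F]$.

\subsection{Convergence of systems}
We measure the distance between two triples by
\[
\|w-w'\|_{L^2(0,T;H)}+\sup_{t\in[0,T]}\|w(t)-w'(t)\|_{V'}+|\mu-\mu'|+|M-M'| .
\]
Let $\delta_R(\sa,\sa')$ be the supremum, over $\Sigma_R(\sa)$, of the distance to $\Sigma_R(\sa')$. We write $\sa_j\rightsquigarrow\sa$ if $\delta_R(\sa_j,\sa)\to0$ for every $R\in\N$. Since $\delta_R$ satisfies the triangle inequality, successive approximations can be combined by a diagonal argument.

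To prove $\sa_j\rightsquigarrow\sa$, it is enough to show that any choice of elements of $\Sigma_R(\sa_j)$, along any subsequence, has a limit point in $\Sigma_R(\sa)$. We always do this with the next lemma, and we do not relabel subsequences.

\begin{lemma}\label{l:comp}
Let $(w_j,\mu_j,M_j)\in\Sigma_R(G_j,g_j)$, with $g_j\rightharpoonup g$ in $L^2(0,T;H)$. Assume that:
\begin{itemize}
\item[(a)] $w_j$ is bounded in $L^\infty(0,T;H)\cap L^2(0,T;V)$;
\item[(b)] for each $\varphi\in\cP$, the function $t\mapsto\int_0^t\la G_jw_j,\varphi\ra$ is the sum of a term bounded in $H^1(0,T)$ and a term tending to zero uniformly.
\end{itemize}
Then a subsequence converges to a triple $(w,\mu,M)$, and $w_j\rightharpoonup w$ in $L^2(0,T;V)$. This triple belongs to $\Sigma_R(G,g)$ if, for all $0\le s<t\le T$ and $\varphi\in\cP$,
\begin{align}
\lim_j\int_s^t\la G_jw_j,\varphi\ra&=\int_s^t\la Gw,\varphi\ra,\label{c}\\
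\liminf_j\int_s^t\big(\|\nabla w_j\|^2+\la G_jw_j,w_j\ra\big)&\ge\int_s^t\big(\|\nabla w\|^2+\la Gw,w\ra\big).\label{d}
\end{align}
\end{lemma}

\begin{proof}
By the equation and the Arzel\`a--Ascoli theorem, every Fourier coefficient of $w_j$ converges uniformly along a subsequence. The bounds
\[
\|(1-\Pi_\Lambda)v\|_{V'}\le\Lambda^{-1}\|v\|,\qquad \|(1-\Pi_\Lambda)v\|\le\Lambda^{-1}\|\nabla v\|
\]
then give convergence in $C([0,T];V')$ and in $L^2(0,T;H)$. We may also assume that $\mu_j$ and $M_j$ converge, and that $w_j(t)\to w(t)$ in $H$ for almost every $t$. The nonlinear term passes to the limit because $w_j\otimes w_j\to w\otimes w$ in $L^1$, so \eqref{c} gives the equation. Finally $\int_s^t\la g_j,w_j\ra\to\int_s^t\la g,w\ra$, and \eqref{d} gives Definition~\ref{d:sol}(ii) for almost every $s$ and $t$.
\end{proof}

\begin{lemma}\label{l:bounded}
The set $\Sigma_R(G_*,g)$ is compact. Moreover, let $X\subset\cP$ be finite-dimensional, let $Z_j\to Z$ weakly$^*$ in $L^\infty(0,T;X)$, and let $g_j\rightharpoonup g$ in $L^2(0,T;H)$. Then $(L_{Z_j},g_j)\rightsquigarrow(L_Z,g)$.
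\end{lemma}

\begin{proof}
In both cases (a) follows from Gr\"onwall's lemma, and (b) follows from (a). For the constant sequence $G_*$, \eqref{c} and \eqref{d} follow from weak convergence and lower semicontinuity. In the second case we use in addition
\[
\la L_{Z_j}w_j,\varphi\ra=\la w_j,L_{Z_j}^*\varphi\ra,\qquad
\la L_{Z_j}w_j,w_j\ra=\int_{\T^d}\nabla Z_j:w_j\otimes w_j\,dx .
\]
The time integrals of these quantities converge because $w_j\to w$ strongly in $L^2(0,T;H)$.
\end{proof}

\section{Construction of the virtual drift and convergence to an eddy viscosity}\label{s:drift}

\subsection{Choice of the directions}
For $n\in\Z^d$ let $D_nw=(n\cdot\nabla)(n\cdot w)$. Let $\cN$ consist of the coordinate vectors $\be_l$, with weight $c_n=4-d$, and of the vectors $\be_l\pm\be_{l'}$, $l<l'$, with weight $c_n=1/2$. These are the usual lattice Boltzmann weights \cite{QHL}, up to a factor. We have $\sum c_nn_1^4=3$ and $\sum c_nn_1^2n_2^2=1$, and the fourth moments that are odd in some coordinate vanish. Therefore
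\[
\sum_{n\in\cN}c_n(n\cdot k)^2(n\cdot v)(n\cdot v')=|k|^2\,v\cdot v'+2(k\cdot v)(k\cdot v') .
\]
By Plancherel's theorem,
\begin{equation}\label{korn}
\sum_{n\in\cN}c_n\la D_nw,D_nz\ra=\la\nabla w,\nabla z\ra\qquad\text{for }w,z\in V .
\end{equation}

\subsection{Definition of the drift}
For $n,m\in\Z^d\setminus\{0\}$ with $n\cdot m=0$ we define
\[
\Gamma_{n,m}w=\PP\big[n\cos(m\cdot x)\,D_nw\big].
\]
Since $(n\cdot\nabla)\cos(m\cdot x)=0$, we have $\la\Gamma_{n,m}w,z\ra=-\la w,\Gamma_{n,m}z\ra$ for $w,z\in V$.

For each $n\in\cN$ fix $m_n\in\Z^d\setminus\{0\}$ orthogonal to $n$. Choose smooth $1$-periodic functions $\rho_n$ that vanish near the integers, have pairwise disjoint supports, and satisfy
\begin{equation}\label{rho}
\frac{|n|^2}{2|m_n|^2}\int_0^1\rho_n^4=\kappa c_n .
\end{equation}
For $j\in\N$ we set $N=j^2$ and $\chi_{n,j}(t)=\rho_n(jt/T_1)\one_{(0,T_1)}(t)\in C_c^\infty(0,T_1)$. The virtual drift is the skew-adjoint operator
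\begin{equation}\label{Gj}
G_j(t)=N\sum_{n\in\cN}\chi_{n,j}(t)^2\,\Gamma_{n,Nm_n}.
\end{equation}

\subsection{The limit}

\begin{prop}\label{p:hom}
Let $g\in L^2(0,T;H)$ and let $Q_j\to0$ in $L^\infty(0,T;\cL(V,V'))$. Then $(G_j+Q_j,g)\rightsquigarrow(G_*,g)$.
\end{prop}

\begin{proof}
Let $(w_j,\mu_j,M_j)\in\Sigma_R(G_j+Q_j,g)$, with $j$ large.

\step{Step 1: Compactness.}{Conditions {\rm(a)} and {\rm(b)} of Lemma~\ref{l:comp} hold.}

Since $\la G_jw_j,w_j\ra=0$ and $\|Q_j\|\le1/2$, the energy inequality gives (a). For $\varphi\in\cP$, the field $G_j\varphi$ has $L^2$ norm $O(N)$ and frequencies of size at least $N/2$. It is therefore bounded in $V'$. Thus $\la G_jw_j,\varphi\ra=-\la w_j,G_j\varphi\ra$ is bounded in $L^2(0,T)$, and (b) follows.

Let $w$ be the limit given by the lemma. By (a), the terms containing $Q_j$ do not contribute to \eqref{c} and \eqref{d}.

\step{Step 2: The corrector.}{Let $\varphi$ be a smooth map from $[0,T]$ to a finite-dimensional subspace of $\cP$, and let $\psi_j=(-\Delta)^{-1}G_j\varphi$. Then, uniformly in time,
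\begin{equation}\label{psi}
\|\psi_j\|_{L^\infty}\le C/N,\qquad \|\partial_t\psi_j\|\le C/j,\qquad \|\nabla\psi_j\|\le C ,
\end{equation}
and
\begin{equation}\label{Gpsi}
G_j\psi_j\rightharpoonup-G_*\varphi\qquad\text{in }L^2(0,T;H).
\end{equation}}

At each time at most one term in \eqref{Gj} is nonzero. Consider that term, and write $m=m_n$, $\chi=\chi_{n,j}$ and $D_n\varphi=\sum_kd_ke^{ik\cdot x}$, where $k$ ranges over a fixed finite set. Since $n\perp m$, we have $P_{k\pm Nm}n=n+O(1/N)$. Hence
\[
\psi_j=\frac{N\chi^2}{2}\sum_{k,\pm}d_k\frac{P_{k\pm Nm}n}{|k\pm Nm|^2}e^{i(k\pm Nm)\cdot x}
=\frac{\chi^2}{2N|m|^2}\sum_{k,\pm}d_k\big(n+O(1/N)\big)e^{i(k\pm Nm)\cdot x}.
\]
Together with $|\partial_t\chi|\le Cj$, this gives \eqref{psi}. The derivative $n\cdot\nabla$ multiplies each term by $i\,n\cdot k$, which is bounded. It follows that
\[
G_j\psi_j=\sum_{n\in\cN}\chi_{n,j}^4\frac{|n|^2}{|m_n|^2}\,\PP\big[n\cos^2(Nm_n\cdot x)\,(n\cdot\nabla)D_n\varphi\big]+O(1/N)
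\]
in $H$, uniformly in time. By \eqref{rho}, the weak limit is $\kappa\one_{(0,T_1)}\sum_nc_n\PP[n(n\cdot\nabla)D_n\varphi]$. By \eqref{korn}, this equals $\kappa\one_{(0,T_1)}\Delta\varphi$.

\step{Step 3: The limit equation.}{Condition \eqref{c} holds with $G=G_*$.}

We test the equation for $w_j$ with $\psi_j$ on $[s,t]$. By \eqref{psi}, the boundary terms and the terms containing $\partial_t\psi_j$, $g$ and $Q_j$ tend to zero. So does the nonlinear term, because $|\la B(w_j,w_j),\psi_j\ra|\le\|w_j\|\|\nabla w_j\|\|\psi_j\|_{L^\infty}$. What remains is
\[
\int_s^t\la\nabla w_j,\nabla\psi_j\ra=-\int_s^t\la G_jw_j,\psi_j\ra+o(1)=\int_s^t\la w_j,G_j\psi_j\ra+o(1).
\]
Using \eqref{Gpsi} and the strong convergence of $w_j$, we get
\begin{equation}\label{cross}
\int_s^t\la\nabla w_j,\nabla\psi_j\ra\to-\int_s^t\la G_*w,\varphi\ra .
\end{equation}
This proves \eqref{c}, since $\la\nabla w_j,\nabla\psi_j\ra=\la w_j,G_j\varphi\ra=-\la G_jw_j,\varphi\ra$.

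\step{Step 4: The limit energy inequality.}{Condition \eqref{d} holds with $G=G_*$.}

For large $j$, the fields $\varphi$ and $\psi_j$ have disjoint sets of frequencies. Moreover, by \eqref{Gpsi},
\[
\int_s^t\|\nabla\psi_j\|^2=\int_s^t\la G_j\varphi,\psi_j\ra=-\int_s^t\la\varphi,G_j\psi_j\ra\to\int_s^t\la G_*\varphi,\varphi\ra .
\]
We integrate the inequality $\|\nabla w_j\|^2\ge2\la\nabla w_j,\nabla(\varphi-\psi_j)\ra-\|\nabla(\varphi-\psi_j)\|^2$ and use \eqref{cross}. This gives
\[
\liminf_j\int_s^t\|\nabla w_j\|^2\ge\int_s^t\big(1+\kappa\one_{(0,T_1)}\big)\big(2\la\nabla w,\nabla\varphi\ra-\|\nabla\varphi\|^2\big).
\]
Letting $\varphi\to w$ in $L^2(0,T;V)$, we obtain \eqref{d}.
\end{proof}

\section{Realization of the virtual drift by a velocity field}\label{s:real}

\subsection{The drift is a limit of commutators}

\begin{lemma}\label{l:comm}
Let $n,m\in\Z^d\setminus\{0\}$ with $n\cdot m=0$. Then $\Gamma_{n,m}$ belongs to the closure in $\cL(V,V')$ of the real span of $\{[L_a,L_b]:a,b\in\cP\}$.
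\end{lemma}

\begin{proof}
Let $K$ be a large integer, $p=Kn$ and $q=m-Kn$. For a unit vector $\alpha\perp n$, let $\beta=P_q\alpha$. Since $\alpha\cdot q=\alpha\cdot m$, we have $|\beta-\alpha|\le C/K$. Here and below, constants depend only on $n$ and $m$. We set
\[
A_1=L_{\alpha e^{ip\cdot x}},\qquad A_2=L_{\beta e^{iq\cdot x}} .
\]
Fix $k\ne0$ and $v\in\mathbb C^d$ with $v\cdot k=0$ and $|v|=1$, and let $k'=k+m$. All the estimates below are uniform in $k$.

\step{Step 1: One interaction.}{We have $A_1(ve^{ik\cdot x})=W_1e^{i(k+p)\cdot x}$ and $A_2(ve^{ik\cdot x})=W_2e^{i(k+q)\cdot x}$, where
\[
K^{-1}W_1=i(v\cdot n)\alpha+O(|k|/K),\qquad K^{-1}W_2=-i(v\cdot n)\alpha+O(|k|/K).
\]}

We claim that $|P_{k+p}\alpha-\alpha|\le2|k|/|p|$. If $|k|\ge|p|/2$, this holds because the left-hand side is at most $1$. Otherwise the left-hand side equals $|\alpha\cdot k|/|k+p|$, and $|k+p|\ge|p|/2$. In the same way, $|P_{k+q}\beta-\beta|\le2|k|/|q|$. The two expansions now follow from \eqref{symbol}, since $v\cdot p=K(v\cdot n)$, $v\cdot q=-K(v\cdot n)+O(1)$ and $|k|\ge1$.

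\step{Step 2: Two interactions.}{We have
\begin{equation}\label{two}
K^{-1}[A_2,A_1](ve^{ik\cdot x})=\Big(-4(v\cdot n)(\alpha\cdot k')P_{k'}\alpha+O(|k||k'|/K)\Big)e^{ik'\cdot x}.
\end{equation}}

By \eqref{symbol} and the sentence after it, the coefficients of $e^{ik'\cdot x}$ in $A_2A_1(ve^{ik\cdot x})$ and in $A_1A_2(ve^{ik\cdot x})$ are, respectively,
\[
iP_{k'}\big[(\beta\cdot k')W_1+(W_1\cdot k')\beta\big],\qquad
iP_{k'}\big[(\alpha\cdot k')W_2+(W_2\cdot k')\alpha\big].
\]
We insert the expansions of Step~1 and subtract.

\step{Step 3: Conclusion.}{Summing over the polarizations gives $\Gamma_{n,m}$.}

Let $\alpha$ range over an orthonormal basis of $n^\perp$. Then $\sum_\alpha(\alpha\cdot k')\alpha=k'-|n|^{-2}(n\cdot k)n$, and $P_{k'}k'=0$. By \eqref{two}, the operator
\[
C_K=\frac{i|n|^2}{4K}\sum_\alpha[A_2,A_1]
\]
maps $ve^{ik\cdot x}$ to $\big(i(n\cdot k)(n\cdot v)P_{k'}n+O(|k||k'|/K)\big)e^{ik'\cdot x}$. The main term is the symbol of $w\mapsto\PP[ne^{im\cdot x}D_nw]$. Since $k\mapsto k'$ is injective, Plancherel's theorem shows that the error has norm $O(1/K)$ from $V$ to $V'$.

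It remains to take real parts. The real part of the main term is $\Gamma_{n,m}$. The real part of $C_K$ is a real linear combination of commutators of the required form, as one sees by splitting $\alpha e^{ip\cdot x}$ and $\beta e^{iq\cdot x}$ into real and imaginary parts.
\end{proof}

\subsection{Commutators are limits of fast oscillations}

\begin{prop}\label{p:osc}
Let $g\in L^2(0,T;H)$ and
\[
G(t)=\sum_{l=1}^{I}\chi_l(t)^2[L_{a_l},L_{b_l}],\qquad a_l,b_l\in\cP,\quad\chi_l\in C_c^\infty(0,T_1).
\]
There exist $U_\omega\in\cD$ such that, as $\omega\to\infty$, $(L_{U_\omega},g)\rightsquigarrow(G,g)$ and $\sup_t\|\int_0^tU_\omega\|\to0$.
\end{prop}

\begin{proof}
We define
\[
Y(t,\sigma)=\sum_{l=1}^I\sqrt{2/l}\,\chi_l(t)\big(a_l\cos l\sigma+b_l\sin l\sigma\big),\qquad
Z=\omega^{-1/2}Y(t,\omega t),\qquad U=U_\omega=\partial_tZ .
\]
These fields take values in a fixed finite-dimensional space. In any norm on that space,
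\[
Z=O(\omega^{-1/2}),\qquad U=\omega^{1/2}\partial_\sigma Y(t,\omega t)+O(\omega^{-1/2}).
\]
Denote the average in $\sigma$ by a bar. A direct computation and \eqref{forms} give
\begin{equation}\label{avg}
\overline{L_YL_{\partial_\sigma Y}}=G,\qquad
2\,\overline{\la L_{\partial_\sigma Y}v,S_Yv\ra}=\la Gv,v\ra\quad\text{for }v\in V .
\end{equation}
Let $(w_\omega,\mu_\omega,M_\omega)\in\Sigma_R(L_U,g)$, and write
\[
\partial_tw_\omega=-L_Uw_\omega+J,\qquad J=\Delta w_\omega-\mu_\omega B(w_\omega,w_\omega)+g .
\]
Constants may depend on $R$, $T$, $g$ and $Y$, but not on $\omega$ or on the solution.

The work $\la S_Uw_\omega,w_\omega\ra$ can be of order $\omega^{1/2}$, and we would like to integrate it by parts in time. A weak solution cannot be tested with $S_Zw_\omega$, so we first truncate. Let $\Lambda=\omega^{3/10}$ and
\[
S_a^\Lambda=S_a-(1-\Pi_\Lambda)S_a(1-\Pi_\Lambda),\qquad q(t)=\la S_Z^\Lambda w_\omega,w_\omega\ra .
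\]

\step{Step 1: A normal form for the energy.}{We have $|q|\le C\omega^{-1/2}\|w_\omega\|^2$ and
\begin{equation}\label{nf}
\la L_Uw_\omega,w_\omega\ra=q'+2\la L_Uw_\omega,S_Z^\Lambda w_\omega\ra+r,
\qquad
|r|\le C\omega^{-1/20}\big(\|\nabla w_\omega\|^2+\|w_\omega\|^4+\|g\|^2\big).
\end{equation}}

The operator $S_Z^\Lambda$ is symmetric, and its norm on $H$ and on $V$ is $O(\omega^{-1/2})$. Its range contains only frequencies $|k|\le\Lambda+C$. Thus $q$ depends on finitely many Fourier coefficients of $w_\omega$. It is absolutely continuous, with
\[
q'=\la S_U^\Lambda w_\omega,w_\omega\ra+2\la J-L_Uw_\omega,S_Z^\Lambda w_\omega\ra .
\]
By \eqref{forms}, the identity in \eqref{nf} holds with
\[
r=\la(S_U-S_U^\Lambda)w_\omega,w_\omega\ra-2\la J,S_Z^\Lambda w_\omega\ra .
\]
The first term is at most $C\omega^{1/2}\Lambda^{-2}\|\nabla w_\omega\|^2=C\omega^{-1/10}\|\nabla w_\omega\|^2$. The terms $\Delta w_\omega$ and $g$ in $J$ contribute at most $C\omega^{-1/2}(\|\nabla w_\omega\|^2+\|g\|^2)$. For the nonlinear term, Bernstein's inequality in dimension $d\le3$ gives
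\[
|\la B(w_\omega,w_\omega),S_Z^\Lambda w_\omega\ra|
\le\|w_\omega\|\,\|\nabla w_\omega\|\,\|S_Z^\Lambda w_\omega\|_{L^\infty}
\le C\Lambda^{3/2}\omega^{-1/2}\|w_\omega\|^2\|\nabla w_\omega\| .
\]
Since $\Lambda^{3/2}\omega^{-1/2}=\omega^{-1/20}$, the bound on $r$ follows.

\step{Step 2: Uniform bounds.}{Condition {\rm(a)} of Lemma~\ref{l:comp} holds for large $\omega$.}

The sizes of $U$ and $Z$ compensate each other, so $|\la L_Uw_\omega,S_Z^\Lambda w_\omega\ra|\le C\|\nabla w_\omega\|\|w_\omega\|$. We insert \eqref{nf} into $\en(t)\le R^2$ and use $q(0)=0$. For large $\omega$ we obtain
\[
\tfrac12\|w_\omega(t)\|^2+\int_0^t\|\nabla w_\omega\|^2
\le y(t):=C+C\int_0^t\big(\|w_\omega\|^2+\omega^{-1/20}\|w_\omega\|^4\big).
\]
The function $y$ is Lipschitz and satisfies $y'\le C(y+\omega^{-1/20}y^2)$. As long as $y\le\omega^{1/20}$, this gives $y\le Ce^{2CT}$. By continuity, for large $\omega$ the latter bound holds on all of $[0,T]$.

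\step{Step 3: The limit equation.}{Conditions {\rm(b)} and \eqref{c} hold.}

Let $\varphi\in\cP$. Testing the equation with $L_Z^*\varphi$, whose time derivative is $L_U^*\varphi$, we find
\[
\int_s^t\la L_Uw_\omega,\varphi\ra
=\Big[\la w_\omega,L_Z^*\varphi\ra\Big]_s^t-\int_s^t\la J,L_Z^*\varphi\ra+\int_s^t\la w_\omega,L_U^*L_Z^*\varphi\ra .
\]
By Step~2, the first two terms on the right are $O(\omega^{-1/2})$. The field $L_U^*L_Z^*\varphi$ is bounded in a fixed finite-dimensional space, which proves (b). Let $w$ be the limit given by Lemma~\ref{l:comp}. By \eqref{avg}, $L_U^*L_Z^*\varphi$ converges weakly$^*$ in time to $G^*\varphi$. Since $w_\omega\to w$ strongly in $L^2(0,T;H)$, \eqref{c} follows.

\step{Step 4: The limit energy inequality.}{Condition \eqref{d} holds.}

By Step~2, $q\to0$ uniformly and $r\to0$ in $L^1(0,T)$. In view of \eqref{nf} and of the lower semicontinuity of $\int_s^t\|\nabla w_\omega\|^2$, it suffices to prove that
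\begin{equation}\label{work}
2\int_s^t\la L_Uw_\omega,S_Z^\Lambda w_\omega\ra\to\int_s^t\la Gw,w\ra .
\end{equation}
Up to an error $O(1/\omega)$, the left-hand side is a finite sum of terms
\[
\int_s^t\theta(\tau,\omega\tau)\la L_aw_\omega,S_b^\Lambda w_\omega\ra\,d\tau ,
\]
with $a,b\in\cP$ fixed and $\theta$ smooth and periodic in its second variable. Since $\|(S_b^\Lambda-S_b)w_\omega\|\le C\Lambda^{-1}\|\nabla w_\omega\|$, we have $S_b^\Lambda w_\omega\to S_bw$ strongly in $L^2(0,T;H)$. The product $\theta(\tau,\omega\tau)w_\omega$ converges weakly to $\overline\theta w$ in $L^2(0,T;H)$, because $w_\omega$ converges strongly. It is bounded in $L^2(0,T;V)$, so it converges weakly there too. Each term therefore tends to $\int_s^t\overline\theta\la L_aw,S_bw\ra$, and \eqref{work} follows from \eqref{avg}.
\end{proof}

\begin{corollary}\label{c:real}
For every $g\in L^2(0,T;H)$ there exist $U_j\in\cD$ such that $(L_{U_j},g)\rightsquigarrow(G_*,g)$ and $\sup_t\|\int_0^tU_j\|\to0$.
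\end{corollary}

\begin{proof}
By Lemma~\ref{l:comm}, each operator $N\Gamma_{n,Nm_n}$ in \eqref{Gj} is within $1/j$, in $\cL(V,V')$, of a finite sum of commutators $[L_a,L_b]$. Here real coefficients have been absorbed into $a$. Making these replacements, we obtain an operator $G_j+Q_j$ of the form treated in Proposition~\ref{p:osc}, with $\|Q_j\|\le C/j$. We conclude by Propositions~\ref{p:hom} and~\ref{p:osc} and a diagonal argument.
\end{proof}

\section{Reduction to low modes}\label{s:low}

The force $f_{U_j}$ that sustains $U_j$ has many Fourier modes. We now replace it with a force in $E$, checking that the method of \cite{AS,Sh} applies to all solutions at once. Let $\cK_0=\{k\in\Z^d:1\le|k|^2\le2\}$, and define
\[
\cK_{l+1}=\cK_l\cup\{p+q:\ p,q\in\cK_l\text{ are not parallel and }|p|\ne|q|\},\qquad E_l=\sum_{k\in\cK_l}H_k .
\]
In particular $E_0=E$.

\begin{lemma}\label{l:sat}
We have $\bigcup_lE_l=\cP$ and
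\[
E_{l+1}\subset E_l+\operatorname{span}\{L_ab:\ a\in H_p,\ b\in H_q,\ p,q\in\cK_l\}.
\]
\end{lemma}

\begin{proof}
Let $k$ have at least two nonzero coordinates and $|k|^2\ge3$. Choose $l$ with $|k_l|$ maximal, and set $p=\operatorname{sign}(k_l)\be_l$ and $q=k-p$. Then $q$ has at least two nonzero coordinates and $|q|<|k|$. By induction on $|k|^2$, all such $k$ are reached. If $k$ lies on a coordinate axis and $|k|\ge2$, we take $p=k+\be_l$ and $q=-\be_l$ with $\be_l\perp k$. This proves the first claim.

For the second, let $p,q$ be non-parallel with $|p|\ne|q|$. By \eqref{symbol}, it suffices to show that the vectors
\[
P_{p+q}[(\alpha\cdot q)\beta+(\beta\cdot p)\alpha],\qquad\alpha\perp p,\quad\beta\perp q,
\]
span $(p+q)^\perp$. Indeed, we can then multiply $\alpha$ by complex scalars and take real parts.

For a vector $v$ in the plane of $p$ and $q$, let $v^\circ$ be its rotation by a right angle in that plane. For $\alpha=p^\circ$ and $\beta=q^\circ$, the expression in brackets equals $(p^\circ\cdot q)(q-p)^\circ$. Its scalar product with $(p+q)^\circ$ is $(p^\circ\cdot q)(|q|^2-|p|^2)\ne0$. If $d=3$, the choice of $\alpha=p^\circ$ and of $\beta$ normal to the plane gives the remaining direction.
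\end{proof}

\begin{prop}\label{p:main}
Let $h\in L^2(0,T;H)$. Let $f_*$ be a bounded measurable map from $(0,T)$ to a finite-dimensional subspace of $\cP$, vanishing on $(T_1,T)$. There exist $U_j\in\cD$ and $f_j\in C_c^\infty((0,T_1);E)$ such that
\[
\sa[U_j,h+f_j]\rightsquigarrow(G_*,h+f_*),\qquad \sup_t\Big\|\int_0^tU_j\Big\|\to0 .
\]
\end{prop}

\begin{proof}
\step{Step 1: Descending one level.}{Let $U\in\cD$ and $f\in C_c^\infty((0,T_1);E_{l+1})$. There exist $\zeta_j,f_j\in C_c^\infty((0,T_1);E_l)$ such that $\sa[U+\zeta_j,h+f_j]\rightsquigarrow\sa[U,h+f]$ and $\sup_t\|\int_0^t\zeta_j\|\to0$.}

By Lemma~\ref{l:sat} we can write
\[
f=\eta+\sum_{\nu=1}^I\phi_\nu(t)L_{a_\nu}b_\nu ,
\]
where $\eta\in C_c^\infty((0,T_1);E_l)$, $\phi_\nu\in C_c^\infty(0,T_1)$, and each $a_\nu$ and each $b_\nu$ belongs to some $H_k$ with $k\in\cK_l$. Let $\chi\in C_c^\infty(0,T_1)$ equal $1$ on the supports of all $\phi_\nu$. We set
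\[
\zeta_j=\sqrt2\sum_{\nu=1}^I\cos(\nu jt)\big(\chi a_\nu-\phi_\nu b_\nu\big),\qquad f_j=\eta+\partial_t\zeta_j .
\]
Then $\zeta_j\to0$ weakly$^*$ in $L^\infty(0,T;E_l)$, and its primitive is $O(1/j)$. Elements of $H_k$ are shear flows, so $B(a_\nu,a_\nu)=B(b_\nu,b_\nu)=0$. Consequently $B(\zeta_j,\zeta_j)\rightharpoonup-\sum_\nu\phi_\nu L_{a_\nu}b_\nu$. The source term of $\sa[U+\zeta_j,h+f_j]$ is
\[
h+\eta-f_U-L_U\zeta_j-B(\zeta_j,\zeta_j)+\Delta\zeta_j ,
\]
which converges weakly in $L^2(0,T;H)$ to $h+f-f_U$. The claim follows from Lemma~\ref{l:bounded}.

\step{Step 2: Conclusion.}{Finitely many descents reach $E$.}

By Corollary~\ref{c:real}, the system $(G_*,h+f_*)$ is a limit of systems $(L_U,h+f_*)$ with $U\in\cD$ having arbitrarily small primitive. Approximating $f_*$ in $L^2(0,T;H)$ by $\tilde f\in\cD$, Lemma~\ref{l:bounded} shows that each of these is a limit of systems
\[
(L_U,h+\tilde f)=\sa[U,\,h+\tilde f+f_U].
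\]
By Lemma~\ref{l:sat}, $\tilde f+f_U$ takes values in some $E_l$. We apply Step~1 $l$ times and conclude by a diagonal argument.
\end{proof}

\section{Proof of the main theorems}\label{s:proofs}

We will use the following consequence of Lemma~\ref{l:bounded}. If $\sa_j\rightsquigarrow(G_*,g)$, then every sequence of elements of $\Sigma_R(\sa_j)$ has a subsequence converging to an element of $\Sigma_R(G_*,g)$.

\begin{proof}[Proof of Theorem~\ref{tB}]
We apply Proposition~\ref{p:main} with $T_1=T$ and $f_*=0$. The primitives of $U_j$ tend to zero, so $U_j\to0$ in the sense of distributions. By Lemma~\ref{l:shift}, $(u_j-U_j,1,\|u_0\|)$ solves $\sa[U_j,h+f_j]$. Hence a subsequence converges to a solution $(v,1,\|u_0\|)$ of $(G_*,h)$ with $v(0)=u_0$. This is a Leray--Hopf solution with viscosity $1+\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tA}]
We prove the conclusion for all solutions $(u,1,M)$ of $(0,h+f)$ with $M\le R$. By density we may assume that $u_1\in\cP$. We set
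\[
\ell=\|S_{u_1}\|_{\cL(H)},\qquad r=h-B(u_1,u_1)+\Delta u_1,\qquad C_0=e^{(2\ell+1)T},\qquad \eta=\frac{\epsilon}{2C_0}.
\]
We choose $T_1\in(0,T)$, and then $\kappa>4\ell$, such that
\begin{equation}\label{choice}
\int_{T_1}^T\|r\|^2\le\eta^2,\qquad
e^{-\kappa T_1}(R+\|u_1\|)^2+\frac2\kappa\int_0^T\|r\|^2\le\eta^2 .
\end{equation}
Let $f_*=-\kappa\one_{(0,T_1)}\Delta u_1$, and let $U_j,f_j$ be given by Proposition~\ref{p:main}.

\step{Step 1: The limit system.}{Every solution $(w,1,M)$ of $(G_*,h+f_*)$ with $M\le R$ satisfies $\|w(t)-u_1\|^2\le2C_0\eta^2$ for $t\in[T_1,T]$.}

By Lemma~\ref{l:shift}, $(w-u_1,1,M+\|u_1\|)$ solves $(G_*+L_{u_1},r)$. Hence $y=\|w-u_1\|^2$ satisfies
\[
y'\le\big(2\ell-2\kappa\one_{(0,T_1)}\big)y+2\|r\|\sqrt y
\]
in the sense of distributions on $(0,T)$. The right-hand side is at most $-\kappa y+2\kappa^{-1}\|r\|^2$ on $(0,T_1)$, and at most $(2\ell+1)y+\|r\|^2$ on $(T_1,T)$. The claim follows from Gr\"onwall's lemma and \eqref{choice}.

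\step{Step 2: The Navier--Stokes equations.}{Some $f_j$ has the required property.}

Suppose not. Then for every $j$ there is a solution $(u_j,1,M_j)$ of $(0,h+f_j)$ with $M_j\le R$ and $\|u_j(T)-u_1\|>\epsilon$. Along a subsequence, $u_j-U_j$ converges in $L^2(0,T;H)$ to a solution $w$ as in Step~1. Since $U_j=0$ on $(T_1,T)$, for large $j$ we have $\|u_j(s)-u_1\|^2\le3C_0\eta^2$ for all $s$ in a subset of $(T_1,T)$ of positive measure.

On $(T_1,T)$ we also have $f_j=0$. By Lemma~\ref{l:shift}, the function $y_j=\|u_j-u_1\|^2$ therefore satisfies $y_j'\le(2\ell+1)y_j+\|r\|^2$ there. We apply Gr\"onwall's lemma from one of the times $s$ above at which the energy inequality starts. This gives
\[
\|u_j(T)-u_1\|^2\le C_0(3C_0\eta^2+\eta^2)\le4C_0^2\eta^2=\epsilon^2 ,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that $f$ has been defined on $[0,k-1]$, and let $R_k=k+\int_0^{k-1}\|f\|$. If $\|u(0)\|\le k-1$, the energy inequality from time $0$ gives
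\[
\|u(0)\|^2+2\int_0^{k-1}\la f,u\ra\le\Big(\|u(0)\|+\int_0^{k-1}\|f\|\Big)^2\le R_k^2 .
\]
Whatever smooth force we choose on $[k-1,k]$, the restriction of $u$ to this interval is therefore a solution in the sense of Definition~\ref{d:sol}, with $\mu=1$ and $M=R_k$. We define $f$ on $[k-1,k]$ by Theorem~\ref{tA}, in the form just proved, with $h=0$, radius $R_k$, target $v_k$ and tolerance $\epsilon_k$. The pieces vanish near the integers, so $f$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tC}]
We may assume that $R\ge1$. Let $T_1=T/2$, and choose $\kappa$ with $e^{-\kappa T}<e^{-2\lambda T}$. By the energy inequality, every solution $(w,\mu,1)$ of $(G_*,0)$ satisfies $\|w(t)\|^2\le e^{-\kappa T}$ for $t\ge T/2$. Let $U_j$ be given by Corollary~\ref{c:real} with $g=0$. Arguing by contradiction as above, we find $U=U_j$ such that every solution $(w,\mu,1)$ of $(L_U,0)$ with $\mu\le R$ satisfies
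\begin{equation}\label{contr}
\frac2T\int_{T/2}^T\|w\|^2\le e^{-2\lambda T}.
\end{equation}
We extend $U$ periodically and set $F=f_U$.

Let $u$ be a Leray--Hopf solution with force $F$ and $M=\|u(0)\|\le R$. By Lemma~\ref{l:shift}, $(u-U,1,M)$ solves $(L_U,0)$. If $M=0$, then $u=U$ by Gr\"onwall's lemma. Otherwise \eqref{contr} applies to the solution $((u-U)/M,M,1)$. Hence there is $s\in(T/2,T)$, at which the energy inequality starts, with $\|u(s)\|\le e^{-\lambda T}M$.

Since $U=0$ on $[s,T]$, the restriction of $u-U$ to $[T,2T]$ is again a solution of $(L_U,0)$, now with bound $e^{-\lambda T}M$. By induction, on $[kT,(k+1)T]$ it is a solution with bound $e^{-\lambda kT}M$. This gives the first estimate. The second follows from Gr\"onwall's lemma on each period.
\end{proof}

\begin{remark}\label{r:R}
Let $d=2$ and $h=0$, and fix $f\in C_c^\infty((0,T);E)$. By the energy and enstrophy identities, $\Phi=\|\nabla u\|^2-\|u\|^2\ge0$ satisfies $\Phi'\le2\|\nabla f\|\sqrt\Phi$. For $u(0)=A\sin(x_2)\be_1$ we have $\Phi(0)=0$, so $\Phi$ is bounded independently of $A$. Then
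\[
\frac{d}{dt}\|u\|^2=-2\|u\|^2-2\Phi+2\la f,u\ra\ge-3\|u\|^2-C ,
\]
and $\|u(T)\|\to\infty$ as $A\to\infty$. Thus the force in Theorem~\ref{tA} cannot be chosen independently of $R$.
\end{remark}

\end{document}
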